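# The existence of cohomological localizations is independent of ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $V=L$, then spaces and spectra can be localized at every generalized cohomology theory. We also construct a countable CW complex $Y$ and a model of ZFC in which neither spaces nor spectra can always be localized at the cohomology theory represented by $\Sigma^\infty Y$. Neither proof uses large cardinals.

## 1. Introduction

Let $E$ be a spectrum. A map of spaces or spectra is an *$E^*$-equivalence* if it induces an isomorphism in $E$-cohomology. An object $L$ is *$E^*$-local* if $\operatorname{map}(-,L)$ sends $E^*$-equivalences to weak equivalences. An *$E^*$-localization* of $X$ is an $E^*$-equivalence from $X$ to a local object.

Bousfield constructed the analogous localizations for homology theories [B1, B2]. Their existence for cohomology theories has been open since the 1970s; see [Ho, CSS, CG]. All known general results assume large cardinals.

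- Casacuberta, Scevenels and Smith [CSS] proved existence from Vopěnka's principle.
- Bagaria, Casacuberta, Mathias and Rosický [BCMR] reduced the assumption to a proper class of supercompact cardinals.
- Casacuberta and Gutiérrez [CG, §4] showed that the weak Vopěnka principle, or a proper class of $\Pi_3$-strong cardinals, suffices. They record that the problem is open in ZFC.

We settle the problem.

**Theorem A.** *Assume $V=L$. For every spectrum $E$ there is a set $J$ of maps of spaces whose local equivalences are exactly the $E^*$-equivalences. The same holds for spectra. In particular, all cohomological localizations exist.*

**Theorem B.** *If ZFC is consistent, then so is ZFC together with the following statement. There is a countable CW complex $Y$ such that, for $E=\Sigma^\infty Y$, some spectrum and some simply connected space have no $E^*$-localization.*

In the model of Theorem B, the $Y^*$-acyclic spectra form a localizing subcategory that is not coreflective (Proposition 4.6). It is therefore not generated by a set, and there is a proper class of localizing subcategories of spectra. Casacuberta, Gutiérrez and Rosický [CGR] proved from Vopěnka's principle that all localizing subcategories of spectra are coreflective. So that statement is not provable in ZFC either.

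**Method and credits.** Bandklayder, Bergner, Griffiths, Johnson and Santhanam [BBGJS] control a localization by finding a set of *test morphisms* that detects its defining condition, which suggests asking when other localizations have such a set. For cohomology, restriction to finite spectra turns acyclicity into the vanishing of a Hom and an $\operatorname{Ext}^1$. In $L$ this yields a set of test morphisms (§2).

The same translation shows how the test can fail. In §3 we isolate two principles that produce a module-theoretic obstruction. In §4 we realize the obstruction by spaces, using a theorem of Lee. In §§5–6 we force the two principles. The trees of conditions used there descend from Shelah's uniformization arguments [Sh1, Sh2]. Eklof and Shelah [ES1, ES2] proved related results for abelian groups.

## 2. Test morphisms in the constructible universe

Brackets denote stable homotopy classes. Let $\mathcal F$ be a skeleton of the homotopy category of finite spectra; it is countable. For a spectrum $X$, let $hX=[-,X]$, an additive functor $\mathcal F^{op}\to\mathrm{Ab}$. We use Adams representability in the form of the exact sequence [CS]
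$$0\to \operatorname{Ext}^1(h\Sigma X,hE)\to [X,E]\to \operatorname{Hom}(hX,hE)\to 0. \tag{1}$$

For an abelian group $A$, put $\widehat A=A^\omega/A^{(\omega)}$. It contains $A$ diagonally, and both $A\mapsto\widehat A$ and $A\mapsto \widehat A/A$ are exact. We use the following diagonal principle.

**(D)** Consider countably many linear equations, each in finitely many unknowns. Suppose the unknowns and right-hand sides lie in groups of the form $\widehat A$, and the coefficients are homomorphisms of the form $\widehat f$. If every finite subsystem is solvable, then so is the whole system.

To see this, choose representatives of the right-hand sides. In the $m$th coordinate, solve the longest solvable initial segment of the first $m$ equations.

Let $\widehat E$ be the cofiber of $\bigvee_\omega E\to\prod_\omega E$. Then $[F,\widehat E]=\widehat{[F,E]}$ for finite $F$.

**Lemma 2.1.** *The functor $hE$ has injective dimension at most $1$. The functors $h\widehat E$ and $h\widehat E/hE$ are injective.*

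*Proof.* A finitely presented functor $C$ is the cokernel of some $hF'\to hF$. Completing $F'\to F$ to a triangle and rotating gives a projective resolution of $C$. It shows that $\operatorname{Ext}^i(C,hE)=0$ for $i>0$.

Any quotient $C$ of a representable functor is a sequential colimit of finitely presented functors $C_n$. Hence $\operatorname{Ext}^2(C,hE)=0$ and $\operatorname{Ext}^1(C,hE)=\lim^1\operatorname{Hom}(C_n,hE)$. With $\widehat E$ in place of $E$, this $\lim^1$ vanishes by (D). Baer's criterion gives all the assertions. ∎

For a module $N$, write ${}^\perp N=\{M:\operatorname{Ext}^1(M,N)=0\}$.

**Theorem 2.2** (Eklof–Trlifaj [ET], Šaroch–Trlifaj [ST]). *Assume $V=L$, and suppose that ${}^\perp N$ is closed under submodules. Then there is an infinite cardinal $\nu$ with the following property. If $M\in{}^\perp N$, every subset of $M$ of size at most $\nu$ lies in a submodule $M'$ of size at most $\nu$ with $M/M'\in{}^\perp N$.*

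The cited theorem says that the associated cotorsion pair is generated by a set; see also [Co, Theorem 1.5]. The form above follows from the Kaplansky theorem for cotorsion pairs and the lemmas of Hill and Eklof [GT, 7.13, 7.10, 6.2].

Theorem 2.2 applies to any functor $N$ of injective dimension at most $1$. Indeed, let $\Lambda$ be the ring obtained by adjoining a unit to $\bigoplus_{F,F'}[F,F']$. The exact functor $A\mapsto (F\mapsto A1_F)$ on right $\Lambda$-modules has the exact right adjoint $N\mapsto\prod_FN(F)$. The adjunction therefore extends to all Ext groups. Apply the theorem to $\prod_F N(F)$ and $\bigoplus_FM(F)$.

*Proof of Theorem A.* Put $N=\prod_{n\in\mathbb Z}h\Sigma^nE$, and take $\nu$ from Theorem 2.2. By (1), a spectrum $X$ is $E^*$-acyclic exactly when $\operatorname{Hom}(hX,N)=\operatorname{Ext}^1(hX,N)=0$.

Let $A\subset X$ be an $E^*$-equivalence of simplicial sets. For $X'\subset X$, put
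$$C(X')=h\Sigma^\infty\big(X'_+/(X'\cap A)_+\big),\qquad M=C(X).$$
The construction $C$ commutes with directed unions. Start with any $X_0\subset X$ of size at most $\nu$. Choose increasing sequences $X_n\subset X$ and $M_n\subset M$, all of size at most $\nu$, such that:

- $\operatorname{im}C(X_n)\subset M_n\subset\operatorname{im}C(X_{n+1})$;
- $\operatorname{Ext}^1(M/M_n,N)=0$;
- the kernel of $C(X_n)\to M$ dies in $C(X_{n+1})$.

For $X'=\bigcup X_n$ we get $C(X')\cong\bigcup M_n$. Every map $M_n\to N$ extends to $M$ and so is zero. Thus $\operatorname{Hom}(C(X'),N)=0$. Also $\operatorname{Ext}^1(C(X'),N)=0$, because $C(X')\subset M$ and $N$ has injective dimension at most $1$. So $X'\cap A\to X'$ is an $E^*$-equivalence.

Let $J$ be a set of representatives of the inclusions of size at most $\nu$ that are $E^*$-equivalences. Replacing $A$ by $A\cup X'$ and iterating, we write $A\to X$ as a transfinite composite of pushouts of maps in $J$. So every $E^*$-equivalence is a $J$-local equivalence. The converse holds because the spaces $\Omega^\infty\Sigma^nE$ are $J$-local. Localization at a set of maps exists [Hi, 4.1.1].

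For spectra, use the same argument with inclusions of CW spectra. ∎

## 3. The algebraic obstruction

Let $\widetilde T$ be the free abelian group on the finitely supported sequences in $\{0,1\}^\omega$. The ring $\widetilde R_m=M_{2^m}(\mathbb Z)$ acts on $\widetilde T$ through the first $m$ digits. Put
$$\widetilde R=\bigcup_m\widetilde R_m,\qquad R_m=\widetilde R_m/2,\qquad R=\widetilde R/2,\qquad T=\widetilde T/2.$$
The ring $R$ is countable, simple and von Neumann regular, hence hereditary. The module $T$ is simple, with $\operatorname{End}_R(T)=\mathbb F_2$. It is not projective, because $R$ has no minimal left ideals. By (D) and Baer's criterion, $\widehat T$ is injective.

Let $e_n\in R$ be the projection onto the sequences beginning with $1^n0$. These idempotents are orthogonal, and
$$T=\bigoplus_n e_nT. \tag{2}$$

Call a left $R$-module $M$ *Whitehead* if $\operatorname{Ext}^1(M,T)=0$. Call it *acyclic* if also $\operatorname{Hom}(M,T)=0$. Submodules of Whitehead modules are Whitehead.

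Cyclic Whitehead modules are projective. Indeed, a left ideal $I$ that is not a direct summand is an infinite direct sum of nonzero principal ideals. Then $\operatorname{Hom}(I,T)$ is uncountable, whereas $\operatorname{Hom}(R,T)$ is countable.

For a regular uncountable cardinal $\theta$, consider the following principle.

**G($\theta$).** There are a set $S\subset\theta$, strictly increasing cofinal maps $\eta_\delta:\omega\to\delta$, and sequences $h_\delta\in T^\omega$, for $\delta\in S$, such that:

1. for each $\gamma<\theta$, the ranges of the $\eta_\delta$ with $\delta\in S\cap\gamma$ have pairwise disjoint cofinite subsets;
2. for each $x:\theta\times\omega\to T$, some $\delta\in S$ satisfies $x(\eta_\delta(n),n)=h_\delta(n)$ for all $n$.

Our two principles are:

**(G)** G($\theta$) holds for every regular uncountable $\theta$.

**(Q)** Every module $H$ with $\operatorname{Hom}(H,T)=0$ is a quotient of an acyclic module.

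**Lemma 3.1.** *Assume (G), and let $\theta$ be an infinite regular cardinal. Let $(N_i)_{i<\theta}$ be a decreasing chain of nonzero submodules of $A$, and put $N_\theta=0$. Suppose that $A/N_j=\lim_{i<j}A/N_i$ for every limit $j\le\theta$. Then:*

*(a) every homomorphism $\varphi:A\to T$ vanishes on some $N_i$ with $i<\theta$;*

*(b) $A$ is not Whitehead.*

*Proof.* **The case $\theta=\omega$.** If (a) fails, choose $y_n\in e_nN_n$ with $\varphi(y_n)\ne0$. Then $y=\sum y_n$ has $e_n\varphi(y)\neq0$ for all $n$, contradicting (2).

For (b), choose nonzero $y_n\in e_nN_n$ for even $n$, and let $y$ be their sum. Then $e_ny\ne0$ exactly for even $n$. If $A$ is Whitehead, $Ry$ is projective, so $y$ has the same annihilator as some idempotent $f\in R_m$. But for $n\ge m$, whether $e_nf=0$ does not depend on $n$. This is a contradiction.

**The case $\theta>\omega$.** Consider the equations
$$e_nz_\delta=e_ny_{\eta_\delta(n)}+c_{\delta,n}\qquad(\delta\in S,\ n<\omega). \tag{3}$$
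Choose $c^0_{\delta,n}\in e_nT$ different from $e_nh_\delta(n)$. By G($\theta$) and (2), the equations with constants $c^0$ have no solution in $T$.

*Claim.* Given $c_{\delta,n}\in e_nN_\delta$ and $a_i\in N_i$, the equations (3) have a solution in $A$ with $y_i\equiv a_i \bmod N_{i+1}$ and such that, for all $j<\theta$,
$$y_i\equiv0\ \ (i\ge j),\qquad z_\delta\equiv\sum_{\eta_\delta(n)<j}e_ny_{\eta_\delta(n)}\ \ (\delta>j)\pmod{N_j}. \tag{4}$$

We construct compatible solutions modulo $N_j$, starting with zero and taking inverse limits at limit stages. To pass from $j$ to $j+1$, lift $y_i$ for $i<j$ and $z_\delta$ for $\delta\le j$ arbitrarily. The errors in (3) for $\delta\le j$ lie in $e_n(N_j/N_{j+1})$. By clause 1 of G($\theta$), we can correct almost all errors for each $\delta$ by changing the $y_i$. We correct the remaining finitely many by changing $z_\delta$. Finally put $y_j=a_j$, and define the other unknowns by (4) at $j+1$. The equations for $\delta>j$ hold because $c_{\delta,n}\in N_{j+1}$. This proves the claim.

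If (a) fails, then $\varphi(N_i)=T$ for all $i<\theta$. Choose $c_{\delta,n}\in e_nN_\delta$ with image $c^0_{\delta,n}$. Applying $\varphi$ to a solution in $A$ gives a contradiction.

For (b), suppose that $A$ is Whitehead. Every cyclic submodule is countable, so it meets some $N_i$ with $i<\theta$ trivially. Hence each $N_i$ contains an uncountable direct sum of nonzero cyclic projectives. Infinitely many of them are isomorphic. Since $R$ is simple, $N_i$ contains a copy of $R$. After passing to a closed unbounded set of indices, we can therefore choose $a_i\in N_i$ with $ra_i\notin N_{i+1}$ for all $r\ne0$.

Let $P$ be the module with generators $y_i,z_\delta$ and relations (3), with $c=0$. The claim gives a map $f:P\to A$. We show that it is injective.

Define $\varepsilon:P\to R^\theta$ by sending $y_i$ to the $i$th unit vector, and $z_\delta$ to the vector with $e_n$ in place $\eta_\delta(n)$ and zero elsewhere. Suppose $\varepsilon(\sum r_iy_i+\sum r'_\delta z_\delta)=0$. Then $r'_\delta e_n=0$ for almost all $n$. By (2) and faithfulness of $T$, we get $r'_\delta=r'_\delta\sum_{n<m}e_n$ for some $m$. So the element is a combination of the $y_i$, and is zero. Thus $\varepsilon$ is injective.

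Now let $0\neq s\in P$. Let $j$ be the first nonzero coordinate of $\varepsilon(s)$, with value $r$. Make the substitutions (4) at $j+1$ in an expression for $s$, obtaining $s'$. Then $\varepsilon(s')$ is the truncation of $\varepsilon(s)$ to coordinates at most $j$, so $s'=ry_j$. Hence $f(s)\equiv ra_j\not\equiv0\bmod N_{j+1}$.

So $P$ embeds in $A$ and is Whitehead. Its relation module is $\bigoplus_{\delta,n}Re_n$. Therefore (3) is solvable in $T$ for all constants $c_{\delta,n}\in e_nT$, contradicting the choice of $c^0$. ∎

**Proposition 3.2.** *Assume (G) and (Q). For every Whitehead module $W$, there are an acyclic module $M$ and a map $\psi:M\to\widehat T$ that does not factor through $W$.*

*Proof.* Choose $0\ne t_m\in e_mT$. Let $H_0\subset\widehat T$ be generated by the class of $(t_m)$. Every $e_n$ kills this generator, so $\operatorname{Hom}(H_0,T)=0$. Thus $H_0$ is cyclic and not projective, so it is not Whitehead.

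We construct an inverse system of surjections $(H_\gamma)$, indexed by the ordinals, in which $\operatorname{Hom}(H_\gamma,T)=0$ and no $H_\gamma$ is Whitehead. At a successor, take a nonsplit extension
$$0\to T\to H_{\gamma+1}\to H_\gamma\to0.$$
A nonzero map $H_{\gamma+1}\to T$ would split it. Also $H_{\gamma+1}$ is not Whitehead, since it contains $T$. At a limit $\gamma$, take the inverse limit. Both properties then follow from Lemma 3.1, applied along a closed cofinal subset of order type $\operatorname{cf}\gamma$.

By induction, $\operatorname{Hom}(M,H_\gamma)\to\operatorname{Hom}(M,H_0)$ is bijective for every acyclic $M$.

Choose $\gamma$ with $|H_\gamma|>|W|$. By (Q), there is a surjection $M\to H_\gamma$ with $M$ acyclic. Let $\psi$ be its composite with $H_\gamma\to H_0\subset\widehat T$.

Suppose that $\psi$ factors through $W$. The image $\overline M$ of $M$ in $W$ is acyclic, being a quotient of $M$ and a submodule of $W$. So $\overline M\to H_0$ lifts to $H_\gamma$. By uniqueness of lifts, the surjection $M\to H_\gamma$ factors through $\overline M$. This contradicts $|H_\gamma|>|W|$. ∎

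## 4. Realizing the obstruction by spaces

We identify pointed spaces with their suspension spectra inside brackets. Call a finite pointed CW complex *admissible* if it is $3$-connected and its reduced integral homology is a finite $2$-group.

We use **Lee's theorem**: a simply connected space with finitely many nonzero homotopy groups, all finite, has trivial reduced stable cohomotopy [L]; see [Y, Corollary 1.4.1].

**Lemma 4.1.** *Let $Z$ be admissible, $W$ a finite spectrum, $c\ge3$ and $l\ge0$. There is a map of spaces $K\to Z$, with $K$ admissible and all its positive-dimensional cells above dimension $c$, such that $[\Sigma^nZ,W]\to[\Sigma^nK,W]$ is injective for $|n|\le l$.*

*Proof.* Lee's theorem applies to the homotopy fiber of the $c$-connected cover $Z\langle c\rangle\to Z$. This fiber is therefore $W^*$-acyclic, and the map is a $W^*$-equivalence.

A homology decomposition writes $Z\langle c\rangle$ as an increasing union of admissible complexes $K_j$ with cells above dimension $c$. The groups $[\Sigma^nK_j,W]$ are finite, so their inverse limit is $[\Sigma^nZ,W]$. This group is also finite, so it injects into $[\Sigma^nK_j,W]$ for large $j$. ∎

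**Lemma 4.2.** *Let $Z$ be admissible and $l\ge0$. There is an admissible $Z^+$, obtained from $Z\vee Z$ by attaching cells above dimension $\dim Z+l+1$, with the following property. Let $\iota_0,\iota_1:Z\to Z^+$ be the inclusions. For $|n|\le l$ and $f\in[\Sigma^nZ^+,Z^+]$, there is a unique $\bar f\in[\Sigma^nZ,Z]$ with*
$$f\iota_0=\iota_0\bar f,\qquad f\iota_1=\iota_1\bar f.$$

*Proof.* Put $Z^0=Z\vee Z$, and consider the stable maps $\ell_0=\iota_0$, $\ell_1=\iota_1$ and $\ell_2=\iota_0-\iota_1$.

For $s=0,1,2$ in turn, let $W_s$ be the stable cofiber of $\ell_s:Z\to Z^s$. Choose $k_s:K_s\to Z$ by Lemma 4.1, with $W=W_s$ and $c=\dim Z^s+l+3$. For $s=0,1$, form $Z^{s+1}$ by attaching a cone along $\iota_sk_s$. For $s=2$, attach a reduced cylinder on $K_2$ along $\iota_0k_2$ and $\iota_1k_2$. In each case $Z^{s+1}$ is stably the cofiber of $\ell_sk_s$. Put $Z^+=Z^3$.

For dimension reasons, $[\Sigma^nZ,Z^s]=[\Sigma^nZ,Z]^2$ for all $s$. So we may regard $f\ell_s$ as a map into $Z^s$. Its restriction to $\Sigma^nK_s$ vanishes in $Z^+$. Again for dimension reasons, it already vanishes in $Z^{s+1}$.

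The map $Z^s\to W_s$ extends over $Z^{s+1}$. Hence the image of $f\ell_s$ in $[\Sigma^nZ,W_s]$ vanishes on $\Sigma^nK_s$, and so is zero. Therefore $f\ell_s=\ell_sf_s$ for some $f_s\in[\Sigma^nZ,Z]$. The identity
$$\iota_0f_0-\iota_1f_1=(\iota_0-\iota_1)f_2$$
gives $f_0=f_1=f_2$. Uniqueness follows from $[\Sigma^nZ,Z^+]=[\Sigma^nZ,Z]^2$. ∎

**The complex $Y$.** Let $Y_0=S^4\cup_2e^5$. Let $Y_{m+1}=Y_m^+$, taking $l=m$, and let $Y$ be the union along the maps $\iota_0$.

Each finitely supported tail $(a_m,a_{m+1},\dots)$ gives an embedding $\cdots\iota_{a_{m+1}}\iota_{a_m}:Y_m\to Y$. Let $\widetilde T_m$ be free abelian on these tails. The cells of $Y$ outside these copies of $Y_m$ lie above dimension $\dim Y_m+m+1$. So, naturally in finite spectra $F$,
$$[F,Y]=[F,Y_m]\otimes\widetilde T_m\qquad\text{if }\dim F\le\dim Y_m+m. \tag{5}$$
In particular, $[S^4,Y]=T$ and $[S^4,\widehat Y]=\widehat T$.

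**The spectrum $B$.** Let $B_m=\bigvee_{s\in2^m}\Sigma^\infty Y_m$. Map the summand $s$ to $B_{m+1}$ by the sum of $\iota_0$ into the summand $s0$ and $\iota_1$ into the summand $s1$. Let $B$ be the telescope. Let $\beta:S^4\to B_0\to B$ be the bottom cell of $B_0$.

For each $m$, the telescope from stage $m$ onward is a wedge of $2^m$ identical spectra. Matrices act on these wedges compatibly as $m$ varies. Thus $[B,X]$ is a left $\widetilde R$-module, naturally in $X$. Using pinch maps, we can realize $\Sigma B$ by a space, and each matrix unit by a self-map of that space.

**Lemma 4.3.** *For each $n$, the $\widetilde R$-module $[\Sigma^nB,Y]$ is an inverse limit of modules $U_m\otimes\widetilde T$, with $U_m$ a finite abelian $2$-group. The maps*
$$\beta^*:[B,Y]\to T,\qquad \beta^*:[B,\widehat Y]\to\widehat T$$
*are $\widetilde R$-linear, and the first is surjective.*

*Proof.* Put $U_m=[\Sigma^nY_m,Y_m]$. For $m\ge|n|$, (5) gives an $\widetilde R_m$-linear identification
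$$[\Sigma^nB_m,Y]=U_m\otimes\mathbb Z^{2^m}\otimes\widetilde T_m=U_m\otimes\widetilde T.$$
By Lemma 4.2, the transition map sends $f\otimes t$ to $\bar f\otimes t$. Since the $U_m$ are finite, the tower is Mittag-Leffler. The Milnor sequence gives the first assertion.

For $n=0$, restriction to $S^4$ has the form $(U_m\to\mathbb F_2)\otimes1$. It is therefore $\widetilde R_m$-linear, and remains so after applying $A\mapsto\widehat A$. As $m$ is arbitrary, both maps $\beta^*$ are $\widetilde R$-linear. The compatible elements $\mathrm{id}\otimes t$ give surjectivity. ∎

**Lemma 4.4.** *Let $M$ be acyclic and let $\psi:M\to\widehat T$ be a homomorphism. There exist:*

- *a $Y^*$-acyclic spectrum $X$ such that $\Sigma^2X$ is a suspension spectrum;*
- *an $\widetilde R$-module $\widetilde M$ with $\widetilde M/2=M$, and a homomorphism $\widetilde M\to[B,X]$;*
- *a map $X\to\widehat Y$ such that the composite $\widetilde M\to[B,X]\to[B,\widehat Y]\to\widehat T$ induces $\psi$.*

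*Proof.* Since $R$ is hereditary, the Eilenberg swindle gives a free resolution $0\to R^{(J)}\to R^{(I)}\to M\to0$. Lift its matrix to a row-finite matrix $A$ over $\widetilde R$, with cokernel $\widetilde M$.

Consider the $\widetilde R$-modules $C$ for which $A:C^I\to C^J$ is bijective. They include $T$, and they are closed under extensions, kernels and inverse limits. By Lemma 4.3 they include every $[\Sigma^nB,Y]$. So the cofiber $X$ of the map $\bigvee_JB\to\bigvee_IB$ given by $A$ is $Y^*$-acyclic.

The entries of $A$ are integer combinations of matrix units, so the double suspension of this map comes from a map of spaces. The inclusions of the summands define $\widetilde M\to[B,X]$.

Put $\Phi=[B,Y]$ and $\Phi_0=\ker(\Phi\to T)$. The map $A$ is bijective on $\Phi_0^\omega$, hence surjective on its quotient $\widehat{\Phi_0}$. Lift the values of $\psi$ on the generators to $g\in\widehat\Phi^{\,I}$. Then $Ag\in(\widehat{\Phi_0})^J$, so we can correct $g$ by an element of $(\widehat{\Phi_0})^I$ to get $Ag=0$. Through $\widehat\Phi\to[B,\widehat Y]$, this gives a map $\bigvee_IB\to\widehat Y$ that extends over $X$. ∎

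For a spectrum $\Gamma$, define
$$W(\Gamma)=[B,\Gamma]\big/\{b: fb\beta=0\text{ for all }f:\Gamma\to\widehat Y\}.$$
By Lemma 4.3, this is an $R$-submodule of a power of $\widehat T$.

**Lemma 4.5.** *If $\Gamma$ is $Y^*$-acyclic, then $W(\Gamma)$ is Whitehead.*

*Proof.* Since $\widehat T$ is injective, it suffices to lift each $\varphi:W(\Gamma)\to\widehat T/T$ to $\widehat T$. Let $Y'$ be the cofiber of the diagonal $\Sigma^\infty Y\to\widehat Y$. Then $hY'=h\widehat Y/hY$.

We claim that $b\beta\mapsto\varphi(\bar b)$ defines a map to $hY'$ from the subfunctor of $h\Gamma$ generated by the elements $b\beta$. A relation among these elements is a map $a:F\to\bigvee_rS^4$, with $F$ finite, such that $(b_1\beta,\dots,b_r\beta)a=0$.

By (5), for large $m$ the kernel of $a^*:T^r\to[F,Y]$ has the form $U\otimes\widetilde T_m$, with $U\subset(\mathbb F_2^{2^m})^r$. So it is the kernel of an $r\times r$ matrix $\rho$ over $R_m$. By exactness, $\ker a^*=\ker\rho$ also holds with $\widehat Y$ or $Y'$ in place of $Y$.

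For every $f:\Gamma\to\widehat Y$, the tuple $(fb_i\beta)_i$ is killed by $a^*$, hence by $\rho$. So $\rho$ kills $(\bar b_i)_i$, and therefore kills $(\varphi\bar b_i)_i$. Thus $a^*(\varphi\bar b_i)_i=0$, proving the claim.

By Lemma 2.1 the map extends to $h\Gamma$. By (1) it is induced by a map $\Gamma\to Y'$. This lifts to some $f:\Gamma\to\widehat Y$, because $[\Gamma,\Sigma Y]=0$. Then $\bar b\mapsto fb\beta$ lifts $\varphi$. ∎

**Proposition 4.6.** *Assume (G) and (Q). Then neither the spectrum $\widehat Y$ nor the space $\Omega^\infty\Sigma^2\widehat Y$ has a $Y^*$-localization. Moreover, the $Y^*$-acyclic spectra are not coreflective.*

*Proof.* We first show that there is no $Y^*$-acyclic spectrum $\Gamma$ through which all the maps $X\to\widehat Y$ of Lemma 4.4 factor. Such a factorization gives homomorphisms
$$\widetilde M\to[B,\Gamma]\to W(\Gamma)\to\widehat T,$$
so $\psi$ factors through $W(\Gamma)$. By Lemma 4.5 and Proposition 3.2, this fails for some $\psi$.

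A coreflection of $\widehat Y$ would be such a $\Gamma$. So would the fiber of a localization of $\widehat Y$.

Finally, let $A=\Omega^\infty\Sigma^2\widehat Y$, and suppose that $A\to LA$ is a localization. The fiber $\Gamma'$ of $\Sigma^\infty A\to\Sigma^\infty LA$ is $Y^*$-acyclic. For $X$ as in Lemma 4.4, write $\Sigma^2X=\Sigma^\infty P$. A map $X\to\widehat Y$ is adjoint to a map $P\to A$. This becomes null in $LA$, since $P$ is acyclic. Hence $\Sigma^\infty P\to\Sigma^\infty A$ lifts to $\Gamma'$. Composing with the counit $\Sigma^\infty A\to\Sigma^2\widehat Y$ shows that $X\to\widehat Y$ factors through $\Gamma=\Sigma^{-2}\Gamma'$, a contradiction. ∎

## 5. Forcing an acyclic module

It remains to prove that (G) and (Q) are jointly consistent. The main step is the following.

**Theorem 5.1.** *Let $\mu$ be an uncountable strong limit cardinal of cofinality $\omega$, and let $\kappa=\mu^+$. Assume GCH at $\mu$, $\kappa$ and $\kappa^+$, and assume G($\theta$) for all regular uncountable $\theta<\mu$. Let $|H|\le\mu$ and $\operatorname{Hom}(H,T)=0$. Then some $\sigma$-closed, $(\mu+1)$-strategically closed, $\kappa^+$-c.c. forcing makes $H$ a quotient of an acyclic module of size at most $\kappa^+$.*

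We add a generic system of linear equations, and then add a solution for every right-hand side. The work lies in showing that the homogeneous system never acquires a nonzero solution. All computations are in characteristic $2$.

### Systems of ladders

Let $F$ be the free $R$-module on symbols $[\alpha]$, for $\alpha<\kappa^+$. Fix a surjection $\chi:F\to H$ with $\chi[\alpha]=0$ for $\alpha\ge\mu$, and put $K=\ker\chi$. For $C\subset\kappa^+$, we extend functions $C\to T$ linearly to the elements of $F$ supported in $C$.

A *ladder* is a sequence $\pi=(\pi_n)$, with $\pi_n\in e_nK$, for which there are ordinals $\alpha_0<\alpha_1<\cdots$ such that $\pi_n-e_n[\alpha_n]$ is supported below $\alpha_n$. The $\alpha_n$ are its *pivots*.

A *coloring* $b$ of a set of ladders assigns to each $\pi$ an element $b(\pi)\in\prod_ne_nT$. A function $x$ *solves $b$ at $\pi$* if $x(\pi_n)=b(\pi)_n$ for almost all $n$.

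A *system* is a pair $(D,\Pi)$, where $D\subset\kappa^+$ has size at most $\mu$, and $\Pi$ is a set of ladders supported in $D$ whose pivot sets have pairwise disjoint cofinite subsets. Write $(D',\Pi')\le(D,\Pi)$ if $D'\supset D$, $\Pi'\supset\Pi$, and each ladder in $\Pi'\setminus\Pi$ has only finitely many pivots in $D$.

A decreasing sequence is *continuous* if its terms at limit indices are the unions of the earlier terms. The union of a continuous decreasing sequence of fewer than $\kappa$ systems is a system below all of them. Indeed, for the ladders first appearing at step $j+1$, we can choose the disjoint cofinite sets inside $D_{j+1}\setminus D_j$.

Call $C\subset D$ *closed* if every ladder of $\Pi$ is either supported in $C$ or has only finitely many pivots in $C$. Closed sets remain closed in stronger systems. A union of two closed sets is closed, and a ladder of $\Pi$ supported in the union is supported in one of them.

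**Lemma 5.2.** *Let $C$ be closed and let $b$ color $\Pi$. Suppose $x:C\to T$ solves $b$ at all ladders supported in $C$. Then $x$ extends to a function on $D$ that solves $b$ at all ladders of $\Pi$.*

*Proof.* For the remaining ladders, choose disjoint cofinite sets of pivots outside $C$. Define $x$ on $D\setminus C$ in increasing order. At a chosen $n$th pivot of $\pi$, pick the value so that $x(\pi_n)=b(\pi)_n$. Elsewhere use zero. ∎

### The iteration

We define posets $\mathbb P_\lambda$ for $\lambda\le\kappa^{++}$. The poset $\mathbb P_0$ consists of the systems, and it adds a set $\Pi^*$ of ladders. At each stage $\xi<\kappa^{++}$ we are given a $\mathbb P_\xi$-name $\dot b_\xi$, forced to be one of the following:

- a coloring of $\Pi^*$ with no solution $\kappa^+\to T$ in $V[G_\xi]$;
- the symbol $*$, which by convention every function solves.

A condition $p\in\mathbb P_\lambda$ consists of a system $(D^p,\Pi^p)$, a set $Z^p\subset\lambda$ of size at most $\mu$, and a *row* $p_\xi$ for each $\xi\in Z^p$. A row is a function from a closed subset of $D^p$ to $T$. Let $p|\xi$ consist of the system and the rows with index below $\xi$. For $\xi\in Z^p$, we require that $p|\xi$ is a condition forcing that $p_\xi$ solves $\dot b_\xi$ at every ladder of $\Pi^p$ supported in $\operatorname{dom}p_\xi$.

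A stronger condition has a stronger system and extends every row. If $a\le p|\xi$ in $\mathbb P_\xi$, the componentwise union $p\cup a$ is a condition. So $\mathbb P_\xi$ is a complete suborder of $\mathbb P_\lambda$.

Call $p$ *full* if all its rows have domain $D^p$.

**Lemma 5.3.** *The union of a continuous decreasing sequence of fewer than $\kappa$ full conditions is a full condition. The full conditions are dense. Consequently they form a $\sigma$-closed, $(\mu+1)$-strategically closed poset, and no $\mu$-sequences are added.*

*Proof.* The first assertion holds because each ladder of the union occurs in a term of the sequence. It gives the closure properties, the strategy being to play unions at limits.

We prove density by induction on $\lambda$. At a limit of cofinality at most $\mu$, extend successive restrictions of $p$ to full conditions along a continuous cofinal sequence, taking unions at limits. At other limits, $Z^p$ is bounded.

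Let $\lambda=\xi+1$, with $\xi\in Z^p$. Choose full conditions $p|\xi\ge a_0\ge a_1\ge\cdots$ such that $a_{j+1}$ decides $\dot b_\xi$ on $\Pi^{a_j}$. Use Lemma 5.2 to extend $p_\xi$ successively to each $D^{a_j}$, and take the union. ∎

Thus the rows with index $\xi$ in the generic filter combine to a solution $x_\xi:\kappa^+\to T$ of $b_\xi$.

Let $\mathcal N$ be an elementary submodel of a sufficiently large $H(\vartheta)$ that contains the relevant parameters, has size $\kappa$, includes $\kappa$, and is closed under $\mu$-sequences. Put $\delta_{\mathcal N}=\mathcal N\cap\kappa^+$. A ladder belongs to $\mathcal N$ exactly when it is supported below $\delta_{\mathcal N}$. Any other ladder has only finitely many pivots below $\delta_{\mathcal N}$.

The *trace* $q^{\mathcal N}$ of $q$ has system $(D^q\cap\mathcal N,\Pi^q\cap\mathcal N)$ and rows $q_\xi|\mathcal N$ for $\xi\in Z^q\cap\mathcal N$. It belongs to $\mathcal N$.

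**Lemma 5.4.** *The trace is a condition. If $r\in\mathcal N$ and $r\le q^{\mathcal N}$, then $q\cup r$ is a common extension of $q$ and $r$, with trace $r$. Hence $\mathbb P_\lambda$ is $\kappa^+$-c.c.*

*Proof.* Let $r\in\mathcal N$ be a condition extending the data $q^{\mathcal N}$. A ladder in $\Pi^q\setminus\Pi^r$ has finitely many pivots in $D^r$, and vice versa. So the union of the two systems is a system extending both. Corresponding rows agree where both are defined. By the remark on unions of closed sets, induction on $\xi$ shows that $(q\cup r)|\xi$ is a condition extending $q|\xi$ and $r|\xi$.

Next we show, by induction on $\xi\in Z^q\cap\mathcal N$, that $(q|\xi)^{\mathcal N}$ forces the requirement on the row $q_\xi|\mathcal N$. Otherwise, by elementarity, some extension of it in $\mathcal N$ forces the opposite. That extension is compatible with $q|\xi$, a contradiction.

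Finally, let $\mathcal A\in\mathcal N$ be a maximal antichain. Every $q^{\mathcal N}$ has an extension in $\mathcal N$ below a member of $\mathcal A\cap\mathcal N$. So every $q$ is compatible with such a member, and $\mathcal A\subset\mathcal N$. ∎

**Lemma 5.5.** *Let $(q_i)_{i\in I}$, with $|I|\le\mu$, be conditions with a common system. Let $\mathcal D$ be dense and open. There are full $q_i'\le q_i$ in $\mathcal D$, with a common system, such that*
$$q_i|\xi=q_j|\xi\ \Longrightarrow\ q'_i|\xi=q'_j|\xi.$$
*If the $q_i$ have a common trace on $\mathcal N$, the $q_i'$ can also be chosen with a common trace.*

*Proof.* We make $\mu$ steps, treating each index cofinally often. To treat $i_0$, choose a full $q\in\mathcal D$ below the current $q_{i_0}$. For each $i$, let $\xi_i\le\lambda$ be maximal with $q_i|\xi_i=q_{i_0}|\xi_i$. Replace $q_i$ by $q_i\cup q|\xi_i$. In the version with traces, also adjoin $q^{\mathcal N}$, using Lemma 5.4. All the required agreements are preserved.

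At limits, take unions. The systems form a continuous sequence, so it remains to check the rows. Fix a row and a ladder $\pi$, and consider the steps after $\pi$ appears.

- If the row is replaced by a row of a full condition, its domain then contains the support of $\pi$.
- The same holds if $\pi\in\mathcal N$ and the trace of such a row is adjoined.
- In all other cases, these steps add only finitely many pivots of $\pi$ in total.

So if the limit domain contains infinitely many pivots of $\pi$, an earlier domain already contained its support. The unions are therefore conditions.

Each final $q_i'$ is the union of a cofinal family of full conditions, and so is full. ∎

### A game

Call a function $\kappa^+\to T$ *null* if it solves the zero coloring of $\Pi^*$. Fix $\lambda$, a $\mathbb P_\lambda$-name $\tau$, and a condition $p$ forcing that $\tau$ is null.

**Lemma 5.6.** *There are a full $r\le p$, sets $Z_0\subset Z_1\subset\cdots$ of size less than $\mu$ with union $Z^r$, and functions $g_n:T^{Z_n}\to T$, with the following properties. If $\operatorname{cf}\lambda=\omega$, each $Z_n$ is bounded in $\lambda$. For all $n$, all $\beta<\kappa^+$ and all $X\subset\lambda$ of size at most $\mu$, there are $\alpha>\beta$ and conditions $q_t\le r$, for $t\in T^{Z_n}$, with a common system, such that:*

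1. *$\alpha\in D^{q_t}$, $\ D^{q_t}\cap\beta\subset D^r$, and $Z^{q_t}\cap X\subset Z^r$;*
2. *$q_t|\xi$ depends only on $t|\xi$;*
3. *$(q_t)_\xi(\alpha)=t(\xi)$ for $\xi\in Z_n$, and $q_t\Vdash\tau(\alpha)=g_n(t)$.*

We call such a family an *$n$-block at $\alpha$*.

*Proof.* Take $\mathcal N$ containing $\lambda,p,\tau$, and put $\alpha=\delta_{\mathcal N}$. Start with a full $r_0\le p$ in $\mathcal N$.

Once $r_m$ is chosen, write $Z^{r_m}$ as an increasing union of sets $Z_{m,n}$ of size less than $\mu$, bounded in $\lambda$ if $\operatorname{cf}\lambda=\omega$. Put $Z_n=\bigcup_{m\le n}Z_{m,n}$.

For $t\in T^{Z_n}$, extend $r_n$ by adding the point $\alpha$, with value $t(\xi)$ in each row $\xi\in Z_n$. There are fewer than $\mu$ such $t$, because $\mu$ is a strong limit. Lemma 5.5 gives full extensions $q^n_t$ that satisfy 2, decide $\tau(\alpha)$, and have a common trace $r_{n+1}\le r_n$. Let $g_n(t)$ be the decided value.

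Put $r=\bigcup r_n$. The conditions $q^n_t\cup r$ have trace $r$, so they satisfy 1–3 for all $\beta,X\in\mathcal N$. The parameters $r$, $(Z_n)$ and $(g_n)$ belong to $\mathcal N$. By elementarity, blocks exist for all $\beta$ and $X$. ∎

Fix these data and put $Z=Z^r$.

A *board* consists of a nonempty set $\mathcal U$ of at most $\mu$ full conditions below $r$ with a common system $(D,\Pi)$, together with elements $w_n\in e_nK$ supported in $D$. We require that each $u\in\mathcal U$ decides each $\tau(w_n)$, and write $\tau^u(w_n)$ for the value.

A *play* consists of some $u\in\mathcal U$ and elements $t_n,t_n'\in T^{Z_n}$ for all $n$. Its *position at $\xi$* consists of $u|\xi$ and all $t_n|\xi$ and $t'_n|\xi$. Its *outcome* is the sequence
$$o_n=\tau^u(w_n)+e_n\big(g_n(t_n)+g_n(t'_n)\big).$$

A *strategy* $\sigma$ assigns an element of $\prod_ne_nT$ to each $\xi\in Z$ and each position at $\xi$. A play *obeys $\sigma$ at $\xi$* if, for almost all $n$,
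$$u_\xi(w_n)+e_n\big(t_n(\xi)+t'_n(\xi)\big)=\sigma(\xi,\text{position at }\xi)_n. \tag{6}$$
When $\xi\in Z_n$, we can always arrange (6) by choosing either $t_n(\xi)$ or $t_n'(\xi)$ appropriately.

**Lemma 5.7.** *Every board has a strategy such that each play obeying it at all $\xi\in Z$ has $o_n=0$ for almost all $n$.*

*Proof.* Choose successively blocks at points $\alpha_0<\alpha_1<\cdots$, where those at $\alpha_{2n}$ and $\alpha_{2n+1}$ are $n$-blocks. Each time, take $\beta\ge\mu$ above all points used by $\mathcal U$ and the earlier blocks, and let $X$ contain all their row indices. Define a ladder
$$\pi_n=w_n+e_n[\alpha_{2n}]+e_n[\alpha_{2n+1}].$$

A play selects $u$ and, through $t_n$ and $t_n'$, one condition from each block. Call these its *components*. The point sets of distinct components meet exactly in $D^r$. Their sets of row indices meet exactly in $Z$.

Let $s^*$ be the union of their systems, with $\pi$ added. It does not depend on the play. A ladder of a component that is not in $\Pi^r$ has only finitely many pivots in $D^r$, and $\pi$ has at most one pivot in each component. Hence $s^*$ is a system extending the system of each component.

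Let $Z^*$ be the set of all row indices used in $\mathcal U$ or in the blocks; it has size at most $\mu$. We recurse on $\xi\in Z^*\cup\{\lambda\}$. For each position at $\xi$ that has obeyed $\sigma$ so far, we define a full $a_\xi\in\mathbb P_\xi$. It extends $s^*$, the earlier $a_\zeta$, and the restrictions to $\xi$ of all components. For $\xi\in Z$, we require it to decide $\dot b_\xi(\pi)$, and let $\sigma$ be the decided value. We put $\sigma=0$ if $\dot b_\xi$ is decided to be $*$, and at positions that have not obeyed.

At the first step, extend $s^*$. At a limit step, extend the union of the earlier conditions, which is a condition by Lemma 5.3. To pass beyond $\xi$, append a row $\xi$ to $a_\xi$ as follows, and then extend.

- If $\xi\notin Z$, at most one component has a row with index $\xi$. Append that row, if there is one.
- If $\xi\in Z$, take the union of the rows of all components. They agree on $D^r$, since $r$ is full. Assign zero to the finitely many $\alpha_j$ not yet in the domain.

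In the second case the new row solves $\dot b_\xi$ at $\pi$, by (6). On the point set of each component, it differs from that component's row by at most one added point. So its domain is closed, and it solves $\dot b_\xi$ at every other ladder supported there. Thus it is a valid row.

Make all choices by a fixed well-ordering. By clause 2 of Lemma 5.6, $a_\xi$ then depends only on the position at $\xi$.

For an obedient play, $a_\lambda$ extends $p$, contains $\pi$, and forces $\tau(\pi_n)=o_n$ for every $n$. Since $p$ forces $\tau$ to be null, almost all $o_n$ vanish. ∎

We need two lemmas to construct boards.

**Lemma 5.8.** *Let $u|\xi=u'|\xi$. Suppose $u$ forces that $y:\kappa^+\to T$ is not in $V[G_\xi]$. Then there are $\alpha\ge\mu$ and extensions of $u$ and $u'$, with equal restrictions to $\xi$, that decide $y(\alpha)$ differently.*

*Proof.* There are $\alpha\ge\mu$ and $v,v'\le u$, with $v|\xi=v'|\xi$, that decide $y(\alpha)$ differently. Otherwise, for $\alpha\ge\mu$, the value $y(\alpha)$ would be the unique value forced by some $v\le u$ with $v|\xi\in G_\xi$. Since $y|\mu\in V$, this would put $y$ in $V[G_\xi]$.

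Now extend $u'\cup v|\xi$ to a condition $u''$ deciding $y(\alpha)$. Pair it with whichever of $v\cup u''|\xi$ and $v'\cup u''|\xi$ gives a different value. ∎

**Lemma 5.9.** *Suppose $p\Vdash\tau\notin V[G_\xi]$ for all $\xi<\lambda$. Let $\xi_0\le\xi_1\le\cdots$ be ordinals below $\lambda$. There is a board with $\mathcal U=\{u_\epsilon:\epsilon\in2^\omega\}$ such that:*

- *$u_\epsilon|\xi_n$ depends only on $\epsilon|n$;*
- *$\tau^{u_\epsilon}(w_n)$ depends only on $\epsilon|(n+1)$, and changes when $\epsilon(n)$ alone changes.*

*Proof.* Starting from $r$, we construct full conditions $u_s$, for $s\in2^n$, with a common system. We maintain that $u_s|\xi_m$ depends only on $s|m$, for $m\le n$.

To pass to level $n+1$, first put $u_{s0}=u_{s1}=u_s$. For each $s$ in turn, apply Lemma 5.8 at $\xi_n$. This extends the pair $u_{s0},u_{s1}$ so that its values for some $\tau(\alpha_s)$ differ by $d_s\ne0$. After this extension, adjoin $u_{s0}|\xi_m$ to every other $u_{s'}$, where $m$ is the first digit at which $s'$ differs from $s$. This preserves the agreements.

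Then use Lemma 5.5 to make all the conditions full, contain all the points $\alpha_s$, and decide all $\tau(\alpha_s)$.

Choose orthogonal nonzero idempotents $f_s\in e_nRe_n$, and $\rho_s\in f_sR$ with $\rho_sd_s\ne0$. Put $w_n=\sum_s\rho_s[\alpha_s]$. Multiplying by $f_s$ shows that $u_{s0}$ and $u_{s1}$ decide $\tau(w_n)$ differently.

Finally, let $u_\epsilon=\bigcup_nu_{\epsilon|n}$. ∎

### No nonzero null function is added

**Proposition 5.10.** *For every $\lambda\le\kappa^{++}$, the only null function in $V[G_\lambda]$ is zero.*

*Proof.* Take a least counterexample $\lambda$, and a condition $p$ forcing that $\tau$ is null and nonzero. Then $p\Vdash\tau\notin V[G_\xi]$ for all $\xi<\lambda$. In each case below we contradict Lemma 5.7.

**Case 1: $\lambda=0$.** No $\mu$-sequences are added, so $\operatorname{Hom}(H,T)$ is still zero. Hence $\tau$ does not vanish on $K$. Choose a full $u\le r$ and $w\in K$, supported in $D^u$, such that $u$ forces $\tau(w)=d\ne0$. Put $w_n=\rho_nw$, where $\rho_n\in e_nR$ and $\rho_nd\ne0$. Since $Z=\varnothing$, the only play on the board $\{u\}$ is obedient. Its outcome is $o_n=\rho_nd\neq0$.

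**Case 2: $\lambda=\xi+1$.** We first show that $p\Vdash\tau+x_\xi\notin V[G_\xi]$. Suppose that some $q\le p$ forces $\tau+x_\xi=\dot y$, for a $\mathbb P_\xi$-name $\dot y$. Then $\dot y$ is forced to solve $\dot b_\xi$, so $q|\xi\Vdash\dot b_\xi=*$. Add to $q$ a ladder $(e_n[\alpha_n])_n$ on new points above $\mu$. Extend the restriction to $\xi$ to decide all $\dot y(\alpha_n)$. Then extend row $\xi$ to these points so that $e_n(x_\xi+\dot y)(\alpha_n)\ne0$ for all $n$. This contradicts the nullity of $\tau$.

Start with the pair $(r,r)$. Apply Lemma 5.8 to $\tau$, then to $\tau+x_\xi$, and then apply Lemma 5.5. We obtain full $u,u'\le r$ with $u|\xi=u'|\xi$, both having a row $\xi$, and two points $\alpha\geq\mu$ of $D^u$ at which both decide $\tau$. Consider the two differences
$$\big(u_\xi(\alpha)-u'_\xi(\alpha),\ \tau^u(\alpha)-\tau^{u'}(\alpha)\big)\in T\oplus T.$$
The submodule they generate lies neither in $T\oplus0$ nor in the diagonal. Since $T$ is simple and $\operatorname{End}(T)=\mathbb F_2$, it contains $0\oplus T$.

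So some $w\in K$, supported on these points, satisfies $u_\xi(w)=u'_\xi(w)$ and $d=\tau^u(w)-\tau^{u'}(w)\ne0$. Put $w_n=\rho_nw$ as in Case 1.

On the board $\{u,u'\}$, construct an obedient play with first entry $u$ by recursion on $Z$. It remains obedient when $u$ is replaced by $u'$. The two outcomes differ by $\rho_nd\ne0$ for every $n$, so they cannot both be eventually zero.

**Case 3: $\operatorname{cf}\lambda=\omega$ or $\operatorname{cf}\lambda\ge\kappa$.** Choose nondecreasing $\xi_n<\lambda$ with $Z_n\subset\xi_n$, and use the board of Lemma 5.9. Put all $t'_m=0$.

Once $\epsilon|n$ is chosen, $u_\epsilon|\xi_n$ is known. We can then continue defining the $t_m(\xi)$ so as to obey the strategy at all $\xi\in Z\cap\xi_n$. This determines $t_n$ completely. Choose $\epsilon(n)$ so that $o_n\ne0$. The resulting play is obedient, and no $o_n$ vanishes.

**Case 4: $\omega<\theta=\operatorname{cf}\lambda<\kappa$.** Then $\theta<\mu$. Take $S,\eta_\delta,h_\delta$ from G($\theta$), and an increasing cofinal sequence $(\lambda_i)_{i<\theta}$ in $\lambda$.

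For each $\delta\in S$, take the board of Lemma 5.9 with all $\xi_n=\lambda_\delta$. Write $w_n^\delta$ for its elements of $K$ and $\sigma_\delta$ for its strategy. All its conditions have the same restriction to $\lambda_\delta$.

We play on all these boards simultaneously. We define shared elements $t_{i,n}\in T^{Z_n}$ for $i<\theta$, and private elements $t'_{\delta,n}\in T^{Z_n}$ that vanish at coordinates at least $\lambda_\delta$. The play on board $\delta$ is
$$\big(u^\delta,\ (t_{\eta_\delta(n),n})_n,\ (t'_{\delta,n})_n\big).$$

Proceed by recursion on $\xi\in Z$. Once all coordinates below $\lambda_\delta$ have been treated, the $t'_{\delta,n}$ are completely known. At that point choose $u^\delta$, digit by digit, so that
$$\tau^{u^\delta}(w_n^\delta)+e_n\big(h_\delta(n)+g_n(t'_{\delta,n})\big)\ne0\quad\text{for all }n. \tag{7}$$

At coordinate $\xi$, first consider the $\delta$ with $\lambda_\delta\le\xi$. They form a bounded subset of $\theta$, and their $u^\delta$ are already chosen. By clause 1 of G($\theta$), we can choose the values $t_{i,n}(\xi)$ so that each of these plays satisfies (6) for almost all $n$. Set any unused values to zero. For the remaining $\delta$, the row $u^\delta_\xi$ does not depend on the later choice of $u^\delta$. Choose $t'_{\delta,n}(\xi)$ to satisfy (6).

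All the plays are now obedient. By clause 2 of G($\theta$), some $\delta$ has $g_n(t_{\eta_\delta(n),n})=h_\delta(n)$ for all $n$. By (7), no term of the outcome on board $\delta$ vanishes. ∎

*Proof of Theorem 5.1.* For $\xi<\kappa^{++}$ we have $|\mathbb P_\xi|\le\kappa^+$. So there are at most $\kappa^{++}$ nice $\mathbb P_\xi$-names for colorings. By the chain condition, every coloring in the final extension appears at an intermediate stage. Use the usual bookkeeping to consider each such name at some later stage $\xi$. Let $\dot b_\xi$ be that coloring if it is still unsolvable, and $*$ otherwise.

Force with the full conditions of $\mathbb P_{\kappa^{++}}$. Every coloring of $\Pi^*$ then has a solution, which is unique by Proposition 5.10. Let $M$ be the cokernel of
$$\bigoplus_{\pi\in\Pi^*,\,n<\omega}Re_n\longrightarrow F\oplus\bigoplus_{\pi\in\Pi^*}Rz_\pi,$$
where the generator indexed by $(\pi,n)$ maps to $e_nz_\pi-\pi_n$. By (2), unique solvability says exactly that $\operatorname{Hom}(-,T)$ sends this map to a bijection. Hence $M$ is acyclic. Since all $\pi_n$ lie in $K$, the map $\chi$ induces a surjection $M\to H$ with $z_\pi\mapsto0$. ∎

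## 6. Proof of Theorem B

Start with a model of $V=L$ that has no inaccessible cardinals. Such a model exists if ZFC is consistent.

**Lemma 6.1.** *(G) holds in every $\sigma$-closed set-forcing extension of this model.*

*Proof.* Let $\theta$ be regular and uncountable. In the ground model $\theta$ is not weakly compact. By Jensen [J], there is a nonreflecting stationary set $S\subset\theta$ of ordinals of cofinality $\omega$, and $\diamondsuit(S)$ holds. Choose any maps $\eta_\delta$.

Clause 1 follows by induction on $\gamma$. At a successor, there is at most one new range, and it meets each earlier range finitely. At a limit, take a club in $\gamma$ disjoint from $S$, and separate the ranges within each of its gaps. Clause 1 persists in all extensions.

Use $\diamondsuit(S)$ to guess, at $\delta$, functions $f_\delta:\delta\times\delta\times\omega\to\delta$ and $v_\delta:\delta\times\delta\times\omega\to T$. Put
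$$i_0=0,\qquad i_{n+1}=f_\delta(i_n,\eta_\delta(n),n),\qquad h_\delta(n)=v_\delta(i_n,\eta_\delta(n),n).$$

Let $q_0$ be a condition and $\dot x$ a name for a function $\theta\times\omega\to T$. By closing off, find conditions $(q_i)_{i<\theta}$ and functions $f,v$ such that $q_{f(i,a,n)}\le q_i$ forces $\dot x(a,n)=v(i,a,n)$. Take $\delta\in S$, closed under $f$, at which $f$ and $v$ are guessed correctly. A lower bound of $(q_{i_n})_n$ forces $\dot x(\eta_\delta(n),n)=h_\delta(n)$ for all $n$. This proves clause 2. ∎

Define a full-support iteration $(\mathbb I_j)_{j\in\mathrm{Ord}}$, choosing names by the well-ordering of $L$. Write $L[\mathbf G_j]$ for the extension by $\mathbb I_j$. At stage $j$, put
$$\mu_j=(|\mathbb I_j|+|j|+\aleph_0)^{+\omega}.$$
In $L[\mathbf G_j]$ this is a strong limit of cofinality $\omega$, and GCH holds from $\mu_j$ upward. Also (G) holds there, because $\mathbb I_j$ is $\sigma$-closed.

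In $L[\mathbf G_j]$, let $H^j$ be the direct sum of representatives of all modules of size at most $|j|+\aleph_0$ with no nonzero map to $T$. Then $|H^j|<\mu_j$. Let the $j$th iterand be the forcing of Theorem 5.1 for $\mu_j$ and $H^j$.

Force with the direct limit of this iteration. By the standard preservation of strategic closure [Cu, §7], the tail from stage $j$ is $(\mu_j+1)$-strategically closed over $L[\mathbf G_j]$. As usual for class iterations with increasingly closed tails [F, Chapter 2], the extension satisfies ZFC, and each of its sets lies in some $L[\mathbf G_j]$.

The extension satisfies (G). Indeed, a witness to G($\theta$) in $L[\mathbf G_j]$ remains a witness when $\mu_j\ge\theta$.

It also satisfies (Q). Any $H$ with $\operatorname{Hom}(H,T)=0$ is isomorphic to a summand of $H^j$ for large $j$. So it is a quotient of the acyclic module added at stage $j$. The acyclicity of that module is a statement about sequences of length $\mu_j^{++}<\mu_{j+1}$, and the later forcing adds no such sequences.

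Proposition 4.6 now gives Theorem B. Together with Theorem A, this shows that, if ZFC is consistent, the existence of all cohomological localizations is independent of ZFC, both for spaces and for spectra. ∎
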